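\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Ag}{\mathsf{A}}
\newcommand{\Fd}{\mathsf{F}_{2d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Rational points on moduli spaces]{Rational points on moduli spaces of abelian varieties and K3 surfaces over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

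\begin{abstract}
We prove that for every prime $p$ and every $g\ge1$, the principally polarized abelian varieties of dimension $g$ over $\F_p(t)$ are Zariski dense in their moduli space. A single isogeny class over $\F_p(t)$ is already dense, and one may impose either good reduction away from three places or arbitrarily large Mordell--Weil rank. When $p\ge5$ and $p^2\nmid d$, we prove that the polarized K3 surfaces of degree $2d$ over $\F_p(t)$ are also dense in their moduli space. Thus rational curves are Zariski dense on these spaces in characteristic $p$, although over $\mathbb{C}$ all but finitely many of them are of general type.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Ag_g$ be the moduli space of principally polarized abelian varieties of dimension $g$, and let $\Fd$ be the moduli space of primitively polarized K3 surfaces of degree $2d$. Over $\mathbb{C}$, the first is of general type for $g\ge7$ \cite{Tai,Mumford83} and the second for $d>61$ \cite{GHS}. In these ranges Lang's conjectures predict that in characteristic zero neither the rational curves nor the points over a fixed number field are Zariski dense.

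Our purpose is to decide the corresponding question in characteristic $p$. We show that rational points over $\F_p(t)$, and hence rational curves, are dense. For abelian varieties there is no restriction on $p$ or $g$. For K3 surfaces we require $p\ge5$ and $p^2\nmid d$.

The reason for the difference is that an elliptic curve over any field of characteristic $p$ has rational isogenies of every degree $p^n$, namely the powers of Frobenius. Both moduli spaces contain many modular curves of $p$-power level. Over $\mathbb{C}$ their genera tend to infinity. Modulo $p$ each of them has a rational component, which comes from a graph of Frobenius. Most of the work lies in showing that these components are not all contained in a hypersurface.

\subsection*{Historical background}

Shioda \cite{Shioda74} found unirational surfaces of general type in characteristic $p$, so Lang's conjectures cannot hold there as stated. Abramovich and Voloch \cite{AV} discuss the problem of finding what remains of them. Gasbarri \cite{Gasbarri} uses inseparable covers to construct non-isotrivial varieties of general type with dense rational points. Bogomolov and Tschinkel \cite{BT} construct surfaces of general type over finite fields which are not uniruled and have a rational curve through every algebraic point. Concei\c{c}\~ao, Ulmer, and Voloch \cite{CUV} show that the uniform bound on rational points of curves, which in characteristic zero follows from Lang's conjectures, fails over $\F_p(t)$.

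The varieties in these works are built to serve as counterexamples. For $\Ag_g$ and $\Fd$, as far as we know, density has been established only for small $g$ and $d$, by means of unirational parametrizations. The well-known rational curves of Moret-Bailly \cite{MB} consist of supersingular points, so they lie in a proper closed subset.

There is also a literature on rational isogeny classes. Over a global function field, an abelian variety is isogenous to only finitely many others by isogenies of degree prime to $p$; see \cite{Zarhin}. Frobenius shows that this fails for $p$-power isogenies, and Helm \cite{Helm} gives a less obvious failure. Theorem~\ref{thm:AV} says that a rational isogeny class can fill out the whole moduli space.

Two of our tools are borrowed. Restricting a Siegel modular form to the modular curves $\tau\mapsto\tau S$, in order to detect its Fourier coefficients, is a technique of Poor and Yuen \cite{PY} over $\mathbb{C}$. The K3 surfaces we use are those of Inose, whose Picard lattices were computed by Shioda \cite{Shioda07}.

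\subsection*{The main results}

We say that a collection of objects over a field $K$ is \emph{dense} in a moduli space $M$ if their moduli points are Zariski dense in $M\otimes K$. This is equivalent to density in $M\otimes\overline K$.

\begin{introthm}\label{thm:AV}
Let $K$ be a global function field, let $E/K$ be an elliptic curve with non-constant $j$-invariant, and let $g\ge1$. The principally polarized abelian varieties $A$ over $K$ for which there is a purely inseparable $K$-isogeny $E^g\to A$ are dense in $\Ag_g$.
\end{introthm}

For $N\ge3$ prime to $p$, let $\Ag_{g,N}$ be the moduli space over $\F_p(\mu_N)$ of principally polarized abelian varieties with symplectic level $N$ structure.

\begin{introcor}\label{cor:AV}
Let $p$ be a prime and let $g\ge1$.
\begin{enumerate}
\item The principally polarized abelian varieties over $\F_p(t)$ with good reduction away from $t=0,1,\infty$ are dense in $\Ag_g$.
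\item For every $r$, those of Mordell--Weil rank at least $r$ over $\F_p(t)$ are dense in $\Ag_g$.
\item The union of the rational curves on $\Ag_g\otimes\F_p$ is Zariski dense.
\item For every $N\ge3$ prime to $p$, there is a smooth affine curve $C$ over a finite extension of $\F_p(\mu_N)$ such that the $C$-valued points of $\Ag_{g,N}$ are dense over the function field of $C$.
\end{enumerate}
\end{introcor}

Part (4) should be compared with Brunebarbe's theorem \cite{Brunebarbe} that for large $N$, every subvariety of $\Ag_{g,N}$ over $\mathbb{C}$ is of general type.

To state the result for K3 surfaces, put
\[
\Lambda_n=U\oplus E_8\oplus E_8\oplus\langle-2p^n\rangle .
\]

\begin{introthm}\label{thm:K3}
Let $p\ge5$, and let $d$ be a positive integer not divisible by $p^2$. The primitively polarized K3 surfaces of degree $2d$ over $K=\F_p(t)$ are dense in $\Fd$. More precisely, it suffices to take those $Y$ with
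\[
\Pic(Y)=\Pic(Y_{\overline K})\cong\Lambda_n\quad\text{for some } n\ge1 .
\]
In particular, the union of the rational curves on $\Fd\otimes\F_p$ is Zariski dense.
\end{introthm}

\subsection*{Overview of the paper}

In Section~\ref{s:frob} we reduce density over $K$ to avoiding closed subsets defined over $\F_p$.

In Section~\ref{s:AV} we attach an abelian variety over $K$ to each positive definite integral matrix whose determinant is a power of $p$. Evaluating Siegel modular forms on these abelian varieties proves Theorem~\ref{thm:AV} and its corollary.

In Section~\ref{s:inose} we show that a K3 surface with Picard lattice $\Lambda_n$ is defined over a rational function field. In Section~\ref{s:def} we find one-parameter deformations of an ordinary K3 surface that avoid a given hypersurface. In Section~\ref{s:lattice} we arrange that the generic fiber has Picard lattice $\Lambda_n$, and we deduce Theorem~\ref{thm:K3}. These three sections do not depend on Section~\ref{s:AV}.

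\subsection*{Notation}

We write $k$ for an algebraic closure of $\F_p$. From now on $\Ag_g$ and $\Fd$ denote coarse moduli spaces over $\F_p$. The lattice $U$ is the hyperbolic plane, and $E_8$ is negative definite. If $L$ is a lattice and $\ell$ is a prime, then $L_\ell=L\otimes\Z_\ell$.

\section{Frobenius twists and density}\label{s:frob}

Let $M$ be a geometrically irreducible variety over $\F_p$, and let $K$ be a global function field of characteristic $p$. For $x\in M(K)$, let $x^{(p)}$ be the point obtained by raising the coordinates of $x$ to the $p$-th power. If $M$ is a moduli space and $x$ classifies an object over $K$, then $x^{(p)}$ classifies its Frobenius twist.

\begin{lemma}\label{lem:frob}
Let $\Sigma\subset M(K)$ be stable under $x\mapsto x^{(p)}$. If no proper closed subset of $M$ contains $\Sigma$, then $\Sigma$ is Zariski dense in $M\otimes K$.
\end{lemma}

\begin{proof}
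Let $\F_Q$ be the constant field of $K$. We first claim that if $a_1,\dots,a_m\in K$ are linearly independent over $\F_Q$, then they are linearly independent over $K^{Q^n}$ for large $n$. Let $V_n\subset K^m$ be the $K$-span of the relations with coefficients in $K^{Q^n}$. These spaces decrease, so they stabilize. The reduced echelon basis of the stable space has entries in $\bigcap_nK^{Q^n}=\F_Q$. It is therefore empty, which proves the claim.

Now let $\Spec B$ be a non-empty affine open subset of $M\otimes\F_Q$, and let $\Sigma'$ be the set of points of $\Sigma$ lying in it. A proper closed subset of $M\otimes\F_Q$ maps onto a proper closed subset of $M$. Hence no non-zero element of $B$ vanishes on $\Sigma'$.

Suppose that $f=\sum a_i\otimes f_i\in K\otimes_{\F_Q}B$ vanishes on $\Sigma'$, where the $a_i$ are linearly independent over $\F_Q$. Since $\Sigma'$ is stable under the $Q$-power Frobenius,
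\[
\sum_ia_if_i(x)^{Q^n}=0\qquad\text{for all } x\in\Sigma' \text{ and } n\ge0 .
\]
By the claim, each $f_i$ vanishes on $\Sigma'$. Thus $f=0$.
\end{proof}

\section{Abelian varieties attached to quadratic forms}\label{s:AV}

In this section $K$ and $E$ are as in Theorem~\ref{thm:AV}. Since $j(E)$ is not constant, $E$ is ordinary. We call a $g\times g$ integer matrix $S$ \emph{admissible} if it is symmetric and positive definite and $\det S$ is a power of $p$.

\subsection{Construction of $A_S$}

Identify $E^g$ with its dual by the product polarization. An admissible matrix $S$ then defines a polarization $S:E^g\to E^g$ of degree $(\det S)^2$. Let $G_S$ be the identity component of its kernel. This is a subgroup scheme over $K$, and we put
\[
A_S=E^g/G_S .
\]
The quotient map $\pi:E^g\to A_S$ is purely inseparable.

\begin{prop}\label{prop:pol}
There is a unique principal polarization $\lambda_S$ of $A_S$ over $K$ such that $\pi^\vee\circ\lambda_S\circ\pi=S$.
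\end{prop}

\begin{proof}
Over $\overline K$ we have $E[p^\infty]\cong\mu_{p^\infty}\times\Q_p/\Z_p$. Hence $G_S$ is of multiplicative type and has order $\det S$. The Weil pairing of $S$ restricts to a homomorphism from $G_S$ to its Cartier dual. The source is connected and the target is \'etale, so this homomorphism is zero.

By \cite[\S23]{MumfordAV}, the polarization $S$ descends to a polarization $\lambda_S$ of $A_S$ over $\overline K$. Comparing degrees shows that $\lambda_S$ is principal. The relation in the statement determines $\lambda_S$, and it shows that a non-zero multiple of $\lambda_S$ is defined over $K$. Therefore $\lambda_S$ is defined over $K$.
\end{proof}

\subsection{Periods}

Choose a place of $K$ where $j(E)$ has a pole. Over a finite extension $F$ of the completion, $E$ is a Tate curve $\Gm/q^{\Z}$ with $\ord q>0$.

Let $(q_{ij})$ be a symmetric $g\times g$ matrix with entries in $F^\times$ such that $(\ord q_{ij})$ is positive definite. The quotient of $\Gm^g$ by the lattice generated by the columns of $(q_{ij})$ is an abelian variety over $F$. Passing to the dual transposes the period matrix, and the identity maps of the torus and of the lattice define a principal polarization \cite[Chapters II and III]{FC}. We call this the \emph{Mumford quotient} with periods $(q_{ij})$.

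\begin{prop}\label{prop:periods}
Over $F$, the pair $(A_S,\lambda_S)$ is the Mumford quotient with periods $q_{ij}=q^{S_{ij}}$.
\end{prop}

\begin{proof}
We have $E^g=\Gm^g/(q^{\Z})^g$, and the endomorphism $S$ of $E^g$ lifts to the endomorphism $S$ of $\Gm^g$. The kernel of the lift is infinitesimal of order $\det S$, so it maps isomorphically onto $G_S$. Hence $A_S$ is the quotient of $\Gm^g$ by the image of $(q^\Z)^g$ under $S$. This image is generated by the columns of $(q^{S_{ij}})$.

In this description, $\pi$ acts by $S$ on the tori and by the identity on the lattices. Its dual acts by the identity on the tori and by $S^t=S$ on the lattices. So if $\lambda$ is the polarization of the Mumford quotient, then $\pi^\vee\circ\lambda\circ\pi=S$. By uniqueness, $\lambda=\lambda_S$.
\end{proof}

\subsection{Fourier expansions}

A Siegel modular form of weight $w$ over $\F_p$ is a section of the $w$-th power of the determinant of the Hodge bundle on the moduli stack of principally polarized abelian varieties. Let $\mathcal{T}_g$ be the set of symmetric positive semi-definite matrices $T$ with $T_{ii}\in\Z$ and $2T_{ij}\in\Z$. We use the following results of Faltings and Chai \cite[IV.5, V.1, and V.2]{FC}.

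\begin{theorem}\label{thm:FC}
Let $g\ge2$.
\begin{enumerate}
\item The spaces $\Ag_g$ and $\Ag_{g,N}$ are geometrically irreducible.
\item A power of the determinant of the Hodge bundle descends to an ample line bundle on $\Ag_g$. In particular, every proper closed subset of $\Ag_g$ lies in the zero locus of a non-zero Siegel modular form.
\item A Siegel modular form $f$ has Fourier coefficients $a(T)\in\F_p$ for $T\in\mathcal{T}_g$, and they are not all zero unless $f=0$. The value of $f$ on the Mumford quotient with periods $(q_{ij})$, with respect to the standard invariant differentials of $\Gm^g$, is
\[
\sum_{T\in\mathcal{T}_g}a(T)\prod_iq_{ii}^{T_{ii}}\prod_{i<j}q_{ij}^{2T_{ij}} .
\]
\end{enumerate}
\end{theorem}

By Proposition~\ref{prop:periods}, the value of $f$ on $(A_S,\lambda_S)$ is
\begin{equation}\label{eq:value}
\sum_{T\in\mathcal{T}_g}a(T)\,q^{\tr(TS)} .
\end{equation}

\subsection{Choice of $S$}

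The next lemma rules out cancellation in \eqref{eq:value}.

\begin{lemma}\label{lem:S}
Let $\mathcal{T}$ be a non-empty subset of $\mathcal{T}_g$. There is an admissible $S$ such that $T\mapsto\tr(TS)$ attains its minimum on $\mathcal{T}$ at exactly one point.
\end{lemma}

\begin{proof}
Choose a real symmetric positive definite matrix $S_0$ of determinant $1$ whose entries on and above the diagonal are linearly independent over $\Q$. The function $T\mapsto\tr(TS_0)$ is injective on $\mathcal{T}_g$, and only finitely many of its values lie below any given bound. So there are $T_0\in\mathcal{T}$ and $c_1>c_0\ge0$ such that $\tr(T_0S_0)=c_0$, and $\tr(TS_0)\ge c_1$ for all other $T\in\mathcal{T}$.

Fix $0<\epsilon<1$ with $(1+\epsilon)c_0<(1-\epsilon)c_1$. Suppose that $S_1$ is a real symmetric matrix with
\[
(1-\epsilon)S_0\le S_1\le(1+\epsilon)S_0
\]
as quadratic forms. Every $T\in\mathcal{T}$ is positive semi-definite, so $\tr(T_0S_1)\le(1+\epsilon)c_0$, while $\tr(TS_1)\ge(1-\epsilon)c_1$ for $T\ne T_0$. Thus $T_0$ is the unique minimizer for $S_1$.

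Write $S_0=C_0^tC_0$ with $C_0\in\mathrm{SL}_g(\R)$. This group is generated by elementary matrices and $\Z[1/p]$ is dense in $\R$, so $\mathrm{SL}_g(\Z[1/p])$ is dense in it. We may therefore take $S_1=C^tC$ with $C\in\mathrm{SL}_g(\Z[1/p])$. For large $e$, the matrix $S=p^eS_1$ is admissible and has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:AV}}

Let $\Sigma$ be the set of moduli points in the statement. It is stable under Frobenius twist, because $A\to A^{(p)}$ is a purely inseparable isogeny. By Lemma~\ref{lem:frob}, it suffices to show that no proper closed subset $Z\subset\Ag_g$ contains $\Sigma$. When $g=1$ this holds because $j(E)$ is not constant.

Let $g\ge2$, and choose a non-zero Siegel modular form $f$ vanishing on $Z$. Apply Lemma~\ref{lem:S} to the set of $T$ with $a(T)\ne0$. For the resulting $S$, the sum \eqref{eq:value} has a unique non-zero term of least valuation, so it is not zero. Hence the moduli point of $(A_S,\lambda_S)$ is a point of $\Sigma$ outside $Z$. \qed

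\subsection{Proof of Corollary~\ref{cor:AV}}

Isogenous abelian varieties have the same places of good reduction and the same rank. For (1), apply Theorem~\ref{thm:AV} to $y^2=x(x-1)(x-t)$ if $p$ is odd, and to $y^2+xy=x^3+t$ if $p=2$. For (2), apply it to $y^2+xy=x^3-t^{p^n+1}$. By \cite{Ulmer}, this curve has non-constant $j$-invariant and rank at least $(p^n-1)/2n$ over $\F_p(t)$.

For (3), note that all but finitely many points of $\Ag_g(\F_p(t))$ are non-constant, and the closure of the image of a non-constant point is a rational curve.

For (4), take $K$ such that $E[N]$ is constant, and let $C$ be an affine curve with function field $K$ over which $E$ has good reduction. If $A$ is as in Theorem~\ref{thm:AV}, then $A[N]\cong E[N]^g$ is constant. So every level $N$ structure on $A$ is defined over $K$. The abelian variety, its polarization, and its level structure all extend over $C$. The points so obtained form the full preimage of a dense set under the finite surjective map from $\Ag_{g,N}$ to $\Ag_g$. They are dense because $\Ag_{g,N}$ is geometrically irreducible. \qed

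\section{K3 surfaces with Picard lattice $\Lambda_n$}\label{s:inose}

For the rest of the paper $p\ge5$. General facts on K3 surfaces and their elliptic fibrations can be found in \cite{Huybrechts}.

\subsection{Inose surfaces}

Let $\Omega$ be an algebraically closed field of characteristic $p$, let $E_1$ and $E_2$ be elliptic curves over $\Omega$, and put $J_i=j(E_i)/1728$. Choose $\alpha$ and $\beta$ with
\begin{equation}\label{eq:alphabeta}
\alpha^3=J_1J_2,\qquad \beta^2=(1-J_1)(1-J_2).
\end{equation}
The \emph{Inose surface} $I(E_1,E_2)$ is the elliptic K3 surface over the $s$-line with equation
\begin{equation}\label{eq:inose}
y^2=x^3-3\alpha s^4x+s^5(s^2-2\beta s+1).
\end{equation}
Up to isomorphism it does not depend on the choice of $\alpha$ and $\beta$. It has fibers of type $\mathrm{II}^*$ at $s=0$ and $s=\infty$.

Away from these two fibers, \eqref{eq:inose} is isomorphic to $y^2=x^3-3\alpha x+s+s^{-1}-2\beta$. By the Jacobian criterion, this surface is singular if and only if $\alpha^3=(\beta\pm1)^2$ for one choice of sign. Since $J_1+J_2=\alpha^3-\beta^2+1$, we have
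\[
(J_1-J_2)^2=\bigl(\alpha^3-(\beta+1)^2\bigr)\bigl(\alpha^3-(\beta-1)^2\bigr).
\]
So the fibration has a third reducible fiber if and only if $J_1=J_2$.

\begin{theorem}[Shioda \cite{Shioda07}]\label{thm:shioda}
If $J_1\ne J_2$, the Mordell--Weil lattice of \eqref{eq:inose} is isometric to $\Hom(E_1,E_2)$ with the quadratic form $2\deg$. Consequently
\[
\Pic I(E_1,E_2)\cong U\oplus E_8\oplus E_8\oplus\Hom(E_1,E_2),
\]
where the square of $\phi\in\Hom(E_1,E_2)$ is $-2\deg\phi$.
\end{theorem}

\subsection{Descent to a rational function field}

\begin{prop}\label{prop:descent}
Let $X$ be a K3 surface over $\Omega$ with $\Pic(X)\cong\Lambda_n$, where $n\ge1$. There are an element $u\in\Omega$ transcendental over $\F_p$ and a K3 surface $Y$ over $\F_p(u)$ such that $Y_\Omega\cong X$ and $\Pic(Y)\to\Pic(Y_\Omega)$ is bijective.
\end{prop}

\begin{proof}
After applying reflections and possibly $-1$, we may assume that a primitive isotropic vector of $U$ is nef. It defines an elliptic fibration with a section. The orthogonal complement of the fiber and the zero section is isometric to $E_8\oplus E_8\oplus\langle-2p^n\rangle$, whose roots span $E_8\oplus E_8$. Hence there are exactly two reducible fibers, and both are of type $\mathrm{II}^*$.

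Place them at $s=0$ and $s=\infty$. A Weierstrass equation then has $a_4=as^4$ and $a_6=s^5(b_2s^2+b_1s+b_0)$ with $b_0b_2\ne0$, and rescaling brings it to the form \eqref{eq:inose}. Solving \eqref{eq:alphabeta} for $J_1$ and $J_2$ gives $X\cong I(E_1,E_2)$. There is no third reducible fiber, so $J_1\neq J_2$.

By Theorem~\ref{thm:shioda}, the group $\Hom(E_1,E_2)$ is generated by a single isogeny $\phi$ of degree $p^n$. Then $\End(E_1)=\Z$, so $J_1$ is transcendental over $\F_p$ and $E_1$ is ordinary. The kernel of $\phi$ is $\mu_{p^a}\times\Z/p^b\Z$ with $a+b=n$. It does not contain $E_1[p]$, so $a=0$ or $b=0$. Thus either $\phi$ or its dual is purely inseparable. Exchanging the curves if necessary, we obtain
\[
J_1=t,\qquad J_2=t^{p^n}
\]
with $t$ transcendental.

Put $\mu=t^{p^n+1}$ and $\nu=(1-t)^{p^n+1}$, and consider the equation
\begin{equation}\label{eq:explicit}
y^2=x^3-3\mu\nu s^4x+s^5\bigl(s^2-2\mu\nu^2s+\mu^2\nu^3\bigr).
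\end{equation}
Over $\Omega$ it rescales to \eqref{eq:inose} with $\alpha^3=\mu=J_1J_2$ and $\beta^2=\nu=(1-J_1)(1-J_2)$. Let $K'$ be the perfect closure of $\F_p(t)$ in $\Omega$, and let $Y'$ be the minimal elliptic surface over $K'$ defined by \eqref{eq:explicit}. Since $K'$ is perfect, $Y'$ is smooth and $Y'_\Omega\cong X$.

The Galois group of $K'$ fixes the zero section. It also fixes each component of the two fibers of type $\mathrm{II}^*$, since their dual graphs have no symmetries. These curves span $U\oplus E_8\oplus E_8$. The orthogonal complement has rank one, and the Galois group acts on it through a character $\chi$ of order at most $2$. The involution $y\mapsto-y$ acts trivially on $U\oplus E_8\oplus E_8$ and by $-1$ on the complement. We twist $Y'$ by $\chi$ using this involution. The Galois group then acts trivially on the geometric Picard group. The zero section supplies a rational point, so every line bundle is defined over $K'$.

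Finally, the twisted surface and a basis of its Picard group descend to $\F_p(u)$, where $u=t^{1/p^m}$ and $m$ is large.
\end{proof}

\subsection{A surface of Picard number $20$}\label{ss:X0}

We fix the following data. Let $E_0$ be an ordinary elliptic curve over a finite field $\F_{p^f}$ with $j(E_0)\notin\F_p$; in particular $f\ge2$. Over $k$, put
\[
X_0=I\bigl(E_0,E_0^{(p)}\bigr),\qquad H=\Hom\bigl(E_0,E_0^{(p)}\bigr),\qquad L=\Pic(X_0).
\]
By Theorem~\ref{thm:shioda}, $L=U\oplus E_8\oplus E_8\oplus H$, which has rank $20$.

The surface $X_0$ is ordinary. Indeed, by \cite{Artin}, an elliptic K3 surface of infinite height has Picard number $22$, and a K3 surface of finite height $m$ has Picard number at most $22-2m$.

Let $h\in U$ be a primitive vector with $h^2=2d$. Moving the decomposition of $L$ by reflections and possibly by $-1$, we arrange that $h$ is nef. We write $P$ for the orthogonal complement of $h$ in $L$, so that
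\[
P=\langle-2d\rangle\oplus E_8\oplus E_8\oplus H .
\]

\begin{lemma}\label{lem:vn}
The lattice $L_p$ is unimodular. Moreover, there is a positive integer $D$ prime to $p$ such that for every $n\ge1$ with $n\equiv1\pmod f$, there is a vector $v_n\in P$ satisfying
\[
v_n^2=-2Dp^n,\qquad v_n\notin pL,\qquad v_n^\perp\cong\Lambda_n .
\]
Here the orthogonal complement is taken in $L$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the Frobenius endomorphism of $E_0$ over $\F_{p^f}$, let $a$ be its trace, and put $\delta=2\varpi-a$. Then $\delta$ has trace zero and degree $D=4p^f-a^2$, which is prime to $p$ because $E_0$ is ordinary. For every $\phi\in H$, the elements $\phi$ and $\phi\circ\delta$ are orthogonal.

Let $\psi\in H$ be the sum of the Frobenius $E_0\to E_0^{(p)}$ and the iterated Verschiebung $E_0=E_0^{(p^f)}\to E_0^{(p)}$. The first is injective on the \'etale part of $E_0[p]$ and kills the connected part. The second does the reverse. So $\deg\psi$ is prime to $p$, and $\psi$ and $\psi\circ\delta$ span a unimodular sublattice of $H_p$ of rank $2$. Hence $H_p$ and $L_p$ are unimodular.

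For $n\equiv1\pmod f$, let $\phi_n:E_0\to E_0^{(p^n)}=E_0^{(p)}$ be the iterated Frobenius, and put $v_n=\phi_n\circ\delta$. Then $v_n^2=-2Dp^n$. Since $\phi_n$ is injective on $k$-points, it is primitive in $H$. Since $v_n$ is injective on $E_0[p](k)$, it is not divisible by $p$. The orthogonal complement of $v_n$ in $H$ is $\Z\phi_n\cong\langle-2p^n\rangle$, which gives the last assertion.
\end{proof}

\section{Deformations of $X_0$}\label{s:def}

\subsection{The moduli stack and canonical coordinates}

Let $\MM$ be the stack over $\F_p$ of K3 surfaces with a primitive, big, and nef line bundle of degree $2d$. Families are allowed to be algebraic spaces. This is a Deligne--Mumford stack of finite type, and the locus $\MM^\circ$ where the line bundle is ample is open \cite{Maulik,MP}. The coarse space of $\MM^\circ$ is $\Fd$. By a theorem of Madapusi Pera \cite{MP}, it is quasi-projective, and it is geometrically irreducible when $p^2\nmid d$.

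We also need the canonical coordinates of Deligne and Illusie \cite[\S\S2.1--2.2]{DI}.

\begin{theorem}\label{thm:DI}
Let $X$ be an ordinary K3 surface over $k$. The base of its universal deformation in characteristic $p$ is a formal torus whose character group is the free $\Z_p$-module $H^2_{\mathrm{cris}}(X/W(k))^{\varphi=p}$ of rank $20$. For a line bundle $\xi$ on $X$, let $q_\xi$ be the character $c_1(\xi)$. Then $\xi$ extends to a given deformation if and only if $q_\xi=1$ on the base of that deformation.
\end{theorem}

The map $\Pic(X_0)\otimes\F_p\to H^2_{\mathrm{dR}}(X_0)$ is injective \cite[Proposition~1.4]{Deligne}, and $L$ has rank $20$. So for $X_0$ the character group in Theorem~\ref{thm:DI} is $L_p$.

Let $R$ be the completed local ring of $\MM\otimes k$ at $(X_0,h)$. It is the ring of functions on the formal subtorus $q_h=1$, whose character group is $L_p/\Z_ph$. Since $L_p$ is unimodular, the cocharacter group is $P_p$. Thus $R$ is a power series ring in $19$ variables, and there is a flat morphism $\Spec R\to\MM$.

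\subsection{One-parameter subgroups}

A vector $v\in P_p$ defines a local homomorphism
\[
\theta_v:R\to k[[z]],\qquad q_\xi\mapsto(1+z)^{\xi\cdot v}.
\]
Let $\mathcal{X}_v$ be the corresponding family over $k[[z]]$, and let $X_v$ be its geometric generic fiber.

\begin{lemma}\label{lem:pic}
Specialization identifies $\Pic(X_v)$ with $\{\xi\in L\mid\xi\cdot v=0\}$.
\end{lemma}

\begin{proof}
Specialization is injective and preserves the intersection form. Suppose that $\xi\cdot v=0$. By Theorem~\ref{thm:DI}, $\xi$ extends to the formal completion of $\mathcal{X}_v$. By Grothendieck's existence theorem for proper algebraic spaces, it extends to $\mathcal{X}_v$.

Conversely, a line bundle on $X_v$ is defined over a finite extension of $k((z))$. Let $\mathcal{O}$ be the ring of integers of that extension. Since $\mathcal{X}_v\otimes\mathcal{O}$ is regular, the line bundle extends to it. If $\xi$ is its specialization, then $(1+z)^{\xi\cdot v}=1$ in $\mathcal{O}$. This forces $\xi\cdot v=0$.
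\end{proof}

\begin{lemma}\label{lem:Phi}
Assume that $p^2\nmid d$, and let $Z\subset\Fd$ be a proper closed subset. There is a non-zero $\Phi\in R$ with the following property. If $\theta_v(\Phi)\ne0$, then $h$ is ample on $X_v$ and the moduli point of $(X_v,h)$ lies outside $Z$.
\end{lemma}

\begin{proof}
The module $P_p$ is not a countable union of submodules of smaller rank. So there is a vector $w\in P_p$ that is orthogonal to no non-zero element of $P$. By Lemma~\ref{lem:pic}, $\Pic(X_w)=\Z h$, and hence $h$ is ample on $X_w$. The preimage of $\MM^\circ$ in $\Spec R$ is therefore a non-empty open set.

By flatness, the generic point of $\Spec R$ maps to a generic point of $\MM^\circ$. As $\Fd$ is irreducible, its image is not in $Z$. So the points of $\Spec R$ that map into $\MM^\circ$ and avoid $Z$ form a non-empty open set. This set contains the locus $\Phi\ne0$ for some non-zero $\Phi$.
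\end{proof}

\subsection{Avoiding a hypersurface}

The squares of the vectors $v_n$ tend to zero $p$-adically. We therefore look for a suitable $v$ near an isotropic vector of $P_p$.

The lattice $P_p$ is the sum of a lattice of rank one and a unimodular lattice of rank $18$. Since $p$ is odd, it has a basis $b_1,\dots,b_{19}$ in which
\begin{equation}\label{eq:form}
\Bigl(\sum_ix_ib_i\Bigr)^2=2x_1x_3+\sum_{i\ne1,3}c_ix_i^2,
\qquad c_i\in\Z_p,\quad c_2\in\Z_p^\times .
\end{equation}

\begin{prop}\label{prop:avoid}
Let $\Phi\in R$ be non-zero. There are an integer $e\ge1$ and a vector $v_*=\sum x_ib_i\in P_p$, with $v_*^2=0$ and $x_1=1$, such that $\theta_v(\Phi)\ne0$ whenever $v\equiv v_*\pmod{p^eP_p}$.
\end{prop}

\begin{proof}
Let $\xi_1,\dots,\xi_{19}$ be the basis of $L_p/\Z_ph$ dual to the $b_i$, and put $z_i=q_{\xi_i}-1$. Then $R=k[[z_1,\dots,z_{19}]]$. Order the monomials lexicographically, comparing first the exponents of $z_{19}$, then those of $z_{18}$, and so on. Let $\prod z_i^{m_i}$ be the least monomial occurring in $\Phi$, and let $B>1$ be a power of $p$ larger than every $m_i$.

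Put $x_i=B^{i-1}$ for $i\ne3$, and put
\[
x_3=-\frac12\sum_{i\ne1,3}c_ix_i^2 .
\]
Then $v_*^2=0$. Since $c_2$ is a unit, $x_3$ is $B^2$ times a unit. Define $e$ by $p^e=pB^{18}$. If $v\equiv v_*\pmod{p^eP_p}$, then for every $i$ the $i$-th coordinate of $v$ is $B^{i-1}$ times a unit. Because we are in characteristic $p$, the series $\theta_v(z_i)$ then has order exactly $B^{i-1}$.

Let $\prod z_i^{m_i'}$ be another monomial occurring in $\Phi$, and let $j$ be the largest index with $m'_j\ne m_j$. Then $m_j'>m_j$, and so
\[
\sum_i(m_i'-m_i)B^{i-1}\ge B^{j-1}-(B-1)\sum_{i<j}B^{i-1}=1 .
\]
Thus the image of the least monomial has smaller order than the image of any other monomial of $\Phi$. It follows that $\theta_v(\Phi)\ne0$.
\end{proof}

\section{Choice of the Picard lattice}\label{s:lattice}

\subsection{Representations with congruence conditions}

The following form of the theorem of Kloosterman and Tartakowsky goes back to Malyshev \cite{Malyshev}. A quantitative version is proved in \cite{Sardari}.

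\begin{theorem}\label{thm:rep}
Let $M$ be a definite integral lattice of rank at least $5$, and let $m\ge1$. There is a constant $c(M,m)$ with the following property. Let $w\in M$, and let $a$ be an integer of the same sign as $M$ with $|a|>c(M,m)$. If for every prime $\ell$ the set $w+mM_\ell$ contains a vector of square $a$, then so does $w+mM$.
\end{theorem}

\begin{prop}\label{prop:lattice}
Let $v_*$ and $e$ be as in Proposition~\ref{prop:avoid}. There are an integer $n\ge1$ and a vector $v\in P$ such that $v\equiv v_*\pmod{p^eP_p}$ and the orthogonal complement of $v$ in $L$ is isometric to $\Lambda_n$.
\end{prop}

\begin{proof}
We will choose $v$ to be equivalent to the vector $v_n$ of Lemma~\ref{lem:vn} under the orthogonal group $\mathrm{O}(L_\ell)$ for every $\ell$.

First let $\ell$ divide $2D$. Write $s_w$ for the reflection in a non-isotropic vector $w$. The vectors $w\in L_\ell$ with $\ord_\ell(w^2)=\ord_\ell(2D)$ form a compact set, which contains every $v_n$. For $w$ in this set and $w'$ near $w$, the isometry $s_{w+w'}s_w$ of $L\otimes\Q_\ell$ depends continuously on $(w,w')$, and it is the identity when $w'=w$. By compactness there is an integer $e_\ell$ such that it preserves $L_\ell$ whenever $w'\equiv w\pmod{\ell^{e_\ell}}$. If moreover $w'^2=w^2$, then it sends $w$ to $w'$. Put
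\[
m_0=\prod_{\ell\mid2D}\ell^{e_\ell}.
\]
This integer is prime to $p$ and does not depend on $n$.

Now take $n\ge e$ with $n\equiv1\pmod f$. Choose $w_n\in P$ congruent to $v_*$ modulo $p^e$ and to $v_n$ modulo $m_0$. For every $\ell$, the set $w_n+p^em_0P_\ell$ contains a vector of square $-2Dp^n$. For $\ell\ne p$ we may take $v_n$. For $\ell=p$, formula \eqref{eq:form} shows that we may take $v_*-Dp^nb_3$. When $n$ is large, Theorem~\ref{thm:rep} therefore gives $v\in P$ with
\[
v^2=v_n^2,\qquad v\equiv v_*\pmod{p^e},\qquad v\equiv v_n\pmod{m_0}.
\]

We check the local equivalences. For $\ell\mid2D$, the equivalence follows from the choice of $m_0$. For $\ell\nmid2Dp$, the square $v^2$ is a unit and $\ell$ is odd. So one of $v\pm v_n$ has unit square, and the reflection in that vector sends $v_n$ to $\mp v$. For $\ell=p$, the vectors $v$ and $v_n$ are primitive vectors of the same square in the unimodular lattice $L_p$, and Witt's theorem over local rings applies \cite[\S4]{Kneser}.

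Hence $v^\perp$ and $v_n^\perp\cong\Lambda_n$ are isometric over every $\Z_\ell$, and both have signature $(1,18)$. By \cite[Corollary~1.13.3]{Nikulin}, an even indefinite lattice of rank $r\geq3$ is unique in its genus if its discriminant group can be generated by $r-2$ elements. The discriminant group of $\Lambda_n$ is cyclic, so $v^\perp\cong\Lambda_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:K3}}

Let $\Sigma\subset\Fd(K)$ be the set of moduli points of the polarized surfaces $Y/K$ with $\Pic(Y)=\Pic(Y_{\overline K})\cong\Lambda_n$ for some $n\ge1$. It is stable under Frobenius twist. By Lemma~\ref{lem:frob}, it suffices to find a point of $\Sigma$ outside a given proper closed subset $Z\subset\Fd$.

Choose $\Phi$ by Lemma~\ref{lem:Phi}, then $v_*$ and $e$ by Proposition~\ref{prop:avoid}, and then $v$ by Proposition~\ref{prop:lattice}. Since $\theta_v(\Phi)\ne0$, the pair $(X_v,h)$ is a primitively polarized K3 surface whose moduli point lies outside $Z$. By Lemma~\ref{lem:pic}, $\Pic(X_v)\cong\Lambda_n$.

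By Proposition~\ref{prop:descent}, the surface $X_v$ and all of its line bundles, including $h$, are defined over a field $\F_p(u)$ isomorphic to $K$. Since $Z$ is defined over $\F_p$, transporting $(X_v,h)$ along this isomorphism gives a point of $\Sigma$ outside $Z$.

The assertion about rational curves follows as in Corollary~\ref{cor:AV}(3). \qed

\subsection{Complement: limits of the method}

Each point we construct is special: it is isogenous to a power of an elliptic curve, or it has Picard number $19$. We do not know whether the abelian varieties over $\F_p(t)$ with endomorphism ring $\Z$ are dense in $\Ag_g$ for large $g$. The argument also says nothing about the moduli space of curves, since the isogenies we use do not preserve the Torelli locus.

The hypothesis $p^2\nmid d$ enters only through the irreducibility of $\Fd$.

\end{document}
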